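\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\FF}{\mathcal{F}}

\begin{document}

\title[Twisted Steinberg homology]{Twisted Steinberg homology of the automorphism group of a free group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $n$ we construct an explicit resolution of length $n-1$ of the Steinberg module of $\mathrm{Aut}\,F_n$. Using it, we identify the Steinberg homology of $\mathrm{Aut}\,F_n$, in all ranks and degrees and with all algebraic coefficients, with the cohomology of a Lie algebra of special derivations. For symmetric powers of the abelianization, this is the depth-graded Lie algebra of Ihara, Drinfeld and Goncharov, and the rank of the free group is the depth.
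\end{abstract}

\section{Introduction}

Let $F_n$ be the free group of rank $n\geq2$. Write $\Gamma_n=\mathrm{Aut}\,F_n$, $H=F_n^{\mathrm{ab}}$ and $H^*=\Hom(H,\Z)$. Working with a presentation of $\Gamma_n$, Satoh \cite{Sa} proved that $H_2(\Gamma_n,H)$ and $H_2(\Gamma_n,H^*)$ vanish after inverting $2$ when $n\geq6$. The stable range is now well understood, by work of Galatius \cite{Ga} for trivial coefficients, and of Djament--Vespa \cite{DV}, Randal-Williams \cite{RW} and Lindell \cite{Li} for tensor powers of $H$ and $H^*$. Much less is known outside that range. Recent progress includes the non-vanishing of the Morita classes \cite{KMP} and machine computations in small rank \cite{GVW}.

As for $GL(n,\Z)$, the unstable problem has two parts. Let $\FF_n$ be the poset of proper non-trivial free factors of $F_n$. Hatcher and Vogtmann \cite{HV} showed that it is homotopy equivalent to a wedge of $(n-2)$-spheres. The group $\St_n=\widetilde H_{n-2}(\FF_n,\Z)$ is called the Steinberg module of $\Gamma_n$. For any $\Gamma_n$-module $V$ there is an exact sequence
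\begin{equation}\label{les}
\cdots\to H^{\Gamma_n}_k(\FF_n,V)\to H_k(\Gamma_n,V)\to H_{k-n+1}(\Gamma_n,\St_n\otimes V)\to\cdots .
\end{equation}
The first term is assembled from the stabilizers of flags of free factors. The third term, the Steinberg homology, measures what these subgroups do not explain. In this paper we describe it in all ranks and degrees. Our first theorem is integral.

\begin{thm}\label{A}
For $n\geq2$ there is an explicit exact sequence of $\Gamma_n$-modules
\[ 0\to K_1\to K_2\to\cdots\to K_n\to\St_n\to0 . \]
The module $K_c$ has one summand for each partition $n=r_1+\dots+r_c$. This summand is induced from a lattice of rank $\prod_i(r_i-1)!$ for the finite group $\prod_r\Sigma_{r+1}\wr\Sigma_{m_r}$, where $m_r$ is the number of parts equal to $r$.

In particular, $\St_n$ is the abelian group generated by symbols $[x_1,\dots,x_n]$, one for each ordered basis of $F_n$, subject to the following relations:
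\begin{description}
\item[(S1)] $[x_{\pi(1)},\dots,x_{\pi(n)}]=\mathrm{sgn}(\pi)\,[x_1,\dots,x_n]$ for $\pi\in\Sigma_n$,
\item[(S2)] $[x_1^{-1},x_2,\dots,x_n]=[x_1,x_2,\dots,x_n]$,
\item[(S3)] $[x_1,x_2,x_3,\dots]=[x_1,x_1x_2,x_3,\dots]+[x_1x_2,x_2,x_3,\dots]$.
\end{description}
\end{thm}

Let $U$ be a cocommutative Hopf algebra over $\Q$, with augmentation ideal $U^+$. Then $\Gamma_n$ acts on $U^{\otimes n}$. For a group ring $U=\Q[G]$, this is the permutation module on $\Hom(F_n,G)$. For a symmetric algebra $U=\Sym\,E$, it is $\Sym(H^*\otimes E)$.

Let $\n=\bigoplus_{r\geq1}\n_r$ be the free Lie algebra on the free $U$-module $Uy$ of rank one, with the diagonal action of $U$. The bracket length $r$ is called the depth. For $a\in\n$, let $D_a$ be the $U$-equivariant derivation of $\n$ with $D_a(y)=[y,a]$. Set
\[ \s(U)=\{a\in\n \mid [y,a]\in U^+\n\},\qquad \{a,b\}=[a,b]+D_a(b)-D_b(a). \]
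This is a Lie algebra graded by depth, and its bracket is the Ihara bracket. Our main theorem is the following.

\begin{thm}\label{B}
For all $n\geq2$, all $c$ and all $U$,
\[ H^{n-c}\bigl(\Gamma_n,\Hom(\St_n,U^{\otimes n})\bigr)\;\cong\;H_c(\s(U))_n , \]
naturally in $U$. The right-hand side is the depth $n$ part of the Lie algebra homology.
\end{thm}

Since $\det^2$ is trivial on $GL(n,\Z)$, every irreducible algebraic representation of $GL(n)$ is isomorphic, as a $\Gamma_n$-module, to a Schur functor $S_\lambda H_\Q$. So part (i) below covers all algebraic coefficients.

\begin{cor}\label{C}
Let $n\geq2$.
\begin{enumerate}
\item[(i)] If $\lambda$ has at most $\dim E$ rows, then $H_{n-c}(\Gamma_n,\St_n\otimes S_\lambda H_\Q)$ is dual to $\Hom_{GL(E)}\bigl(S_\lambda E,\,H_c(\s(\Sym\,E))_n\bigr)$.
\item[(ii)] Let $V=H^{\otimes p}\otimes(H^*)^{\otimes q}\otimes\Z[1/(n+1)!]$ and $d=p+q$. Then $H_i(\Gamma_n,\St_n\otimes V)=0$ unless $n-1-d/2\leq i\leq n-1$. If $d\leq1$, it vanishes for all $i$. On the other hand,
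\[ H_i(\Gamma_n,\St_n\otimes H_\Q^{\otimes2})=\Q\quad\text{for } i=n-2,\ n-1 . \]
\item[(iii)] Let $\St(\Z^n)$ be the Steinberg module of $GL(n,\Z)$. For every $\Q[GL(n,\Z)]$-module $V$, the natural map
\[ H_i(\Gamma_n,\St_n\otimes V)\to H_i(GL(n,\Z),\St(\Z^n)\otimes V) \]
is bijective for $i=0$ and surjective for $i=1$.
\end{enumerate}
\end{cor}

By (ii), the projective dimension of $\St_n\otimes\Q$ is exactly $n-1$. By (ii) and (\ref{les}), the map $H_k^{\Gamma_n}(\FF_n,V)\to H_k(\Gamma_n,V)$ is an isomorphism for $k<2n-3-d/2$. This is within a bounded distance of the virtual cohomological dimension $2n-2$.

The closest earlier work on $\St_n$ is that of Himes, Miller, Nariman and Putman \cite{HMNP}. Building on Sadofschi Costa \cite{SC}, they showed that the untwisted rational Steinberg homology vanishes in degrees $0$ and $1$, and that $\St_5$ is not the rational dualizing module. The relations (S1)--(S3) are a non-commutative form of Bykovskii's presentation of $\St(\Z^n)$ \cite{By}.

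Theorem \ref{B} is closest to work of Goncharov \cite{Go1,Go2}. The Lie algebras $\s(\Q[x]\otimes\Q[\mu_N])$ are, up to conventions, his depth-graded Lie algebras of special equivariant derivations. They receive the depth-graded Galois and motivic Lie algebras which govern multiple zeta values and their cyclotomic analogues; see also \cite{Br}. Goncharov related the cohomology of his dihedral Lie algebras, which are cut out by further equations, to that of $GL(n,\Z)$ in small depth $n$. For this he mapped trivalent trees to Voronoi cells. Theorem \ref{B} shows that for the full Lie algebra of special derivations there is an exact correspondence in every depth, and that the group which appears is $\mathrm{Aut}\,F_n$. The use of spaces of trees to produce Lie algebras from moduli of graphs goes back to Kontsevich; see \cite{CV}.

We do not determine the unstable groups $H_k(\Gamma_n,V)$ themselves, since the first term of (\ref{les}) remains unknown. Nor do we obtain a closed formula for $H_*(\s(U))$ in general.

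The proof runs as follows. The poset $\FF_n$ is equivalent to the complex of sphere systems in which the piece containing the base point is not simply connected. We filter the remaining systems by the spheres adjacent to that piece. All contributions cancel except those whose dual graph becomes a forest when its base point is removed. These forests form the resolution. The transposed differential joins two trees, and we identify it with the Ihara bracket. Section \ref{2} collects the tools, and Section \ref{3} contains the proofs.

\section{Tools for the proofs}\label{2}

\subsection{Sphere complexes}

Let $M_{g,s}$ be the connected sum of $g$ copies of $S^1\times S^2$ with $s$ open balls removed. The vertices of the simplicial complex $\mathbb S(M_{g,s})$ are the isotopy classes of embedded spheres which neither bound a ball nor are parallel to the boundary. Its simplices are the systems of such spheres that can be realized disjointly. The manifolds obtained by cutting along a system are called its pieces. The link of a simplex is the join of the sphere complexes of its pieces.

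For a simplicial complex $X$, we write $C(X)$ for its augmented chain complex, \emph{graded by the number of vertices}. With this grading, joins correspond to tensor products.

\begin{thm}[Hatcher \cite{Ha}; Robinson--Whitehouse \cite{RoW}]\label{sph}
If $g\geq1$, then $\mathbb S(M_{g,s})$ is contractible. If $s\geq3$, then the homology of $C(\mathbb S(M_{0,s}))$ is concentrated in the top degree $s-3$, where it is free of rank $(s-2)!$.
\end{thm}

Here $\mathbb S(M_{0,s})$ is the complex of trees with $s$ labelled leaves, and its top simplices are the trivalent trees.

Put $\mathbb S_n=\mathbb S(M_{n,1})$, and take the base point of $M_{n,1}$ on its boundary. The group $\Gamma_n$ acts on $\mathbb S_n$. We use the standard dictionary between sphere systems and free splittings \cite{Ha,HV2,AS}. The dual graph of a simplex $\sigma$ is a splitting of $F_n$ as a graph of groups with trivial edge groups. It has a base vertex $*$, given by the piece that contains the boundary. Equivalently, $\sigma$ is an $F_n$-tree with a chosen vertex. Deleting a sphere contracts the corresponding edge.

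We denote the group of the base vertex by $A(\sigma)$. It is a proper free factor of $F_n$, possibly trivial. The systems with simply connected pieces correspond bijectively to the marked pointed graphs in which $*$ has valence at least $2$ and the other vertices have valence at least $3$. A marking is an identification of $\pi_1(G,*)$ with $F_n$.

\begin{thm}[Br\"uck--Gupta \cite{BG}]\label{rel}
Let $B$ be a proper non-trivial free factor of $F_n$. The subcomplex of the free splitting complex of $F_n$ formed by the splittings in which $B$ is elliptic is contractible.
\end{thm}

\subsection{Forests}

We call a pointed graph $G$ of rank $n$ a \emph{$c$-forest} if all vertices other than $*$ are trivalent and $G\setminus\{*\}$ has $c$ components, all contractible. Thus $G$ is obtained from $c$ trivalent trees by gluing all their leaves to $*$. A tree may be a single edge, which becomes a loop. A tree with $r+1$ leaves has $2r-1$ edges and contributes $r$ to the rank. Hence $G$ has $2n-c$ edges, and $*$ has valence $n+c$.

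An orientation of $G$ is an ordering of its edges up to even permutations. Let $P_c\subset C(\mathbb S_n)$ be the span of the oriented marked $c$-forests. We define two maps on $P_c$, both with the simplicial signs.
\begin{itemize}
\item The map $\partial'$ is the sum of the contractions of the edges which do not meet $*$. Its values are combinations of graphs with one $4$-valent vertex away from $*$. We denote the span of these graphs by $P'_c$.
\item The map $\partial''$ is the sum of the contractions of the edges with exactly one end at $*$. Such a contraction breaks one tree into two, so $\partial''P_c\subset P_{c+1}$.
\end{itemize}
The modules in Theorem \ref{A} are
\[ K_c=\ker(\partial':P_c\to P'_c), \]
and the differential is $\partial''$.

\subsection{Labelled trees}

For a $\Q$-vector space $W$, let $T_r(W)$ be spanned by the trivalent trees with $r+1$ leaves labelled multilinearly by $W$ and with a cyclic order at each trivalent vertex, modulo antisymmetry and the Jacobi (IHX) relation. For Lie words $p$ and $q$, let $\langle p,q\rangle$ be the tree obtained by joining their roots. Then $\langle p,q\rangle=\langle q,p\rangle$ and $\langle p,[q,q']\rangle=\langle[p,q],q'\rangle$.

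If $l$ is a leaf of a tree $t$, let $w_l$ be its label, and let $t_l$ be the Lie word obtained by taking $l$ as the root. It is classical \cite{Dr,Le} that
\begin{equation}\label{eta}
0\to T_r(W)\xrightarrow{\ \eta\ }W\otimes\Lie_r(W)\xrightarrow{[\,,\,]}\Lie_{r+1}(W)\to0,
\qquad \eta(t)=\sum_l w_l\otimes t_l ,
\end{equation}
is exact. A subscript $U$ will denote coinvariants, so that $N_U=N/U^+N$.

\begin{lem}\label{trees}
There is an isomorphism $T_r(Uy)_U\cong\s(U)_r$. It sends $t$ to the element $a$ such that $\eta(t)=y\otimes a$ in $(Uy\otimes\n_r)_U$.
\end{lem}

\begin{proof}
The sequence (\ref{eta}) is obtained by tensoring a split exact sequence of $\Q[\Sigma_{r+1}]$-modules with $W^{\otimes(r+1)}$. Take $W=Uy$. Since $U$ is cocommutative, its diagonal action commutes with $\Sigma_{r+1}$. Hence (\ref{eta}) stays exact on taking $U$-coinvariants. As $Uy$ is free of rank one, $a\mapsto y\otimes a$ is an isomorphism $\n_r\to(Uy\otimes\n_r)_U$. The second map becomes $a\mapsto[y,a]\in(\n_{r+1})_U$, whose kernel is $\s(U)_r$.
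\end{proof}

\begin{lem}\label{or}
For a trivalent tree, an ordering of the edges up to even permutations is equivalent to a choice of cyclic orders at the trivalent vertices up to an even number of reversals. Under this equivalence, the sum of the three expansions of a $4$-valent vertex, with the new edge placed first, is the Jacobi relation.
\end{lem}

\begin{proof}
Given cyclic orders, choose an edge $e$ and list it first. At each trivalent vertex, list the two edges pointing away from $e$, in the cyclic order which starts after the edge pointing towards $e$. The order of the vertices is irrelevant, since each contributes two edges. Suppose we replace $e$ by an adjacent edge. Then the three edges at their common vertex are permuted cyclically, and the other pairs do not change. So the orientation is independent of $e$. Reversing one cyclic order changes its sign. This proves the first assertion.

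Let a $4$-valent vertex have edges $f,a,b,c$. Use $f$ as the first edge, and call the new edge $e$. The expansion $[[a,b],c]$ has the ordering $(f,e,c,a,b,\dots)=-(e,f,a,b,c,\dots)$. This is invariant under cyclic permutations of $a,b,c$, which proves the second assertion.
\end{proof}

Finally we recall the coefficient modules; see \cite{CK}. There is a contravariant functor $M$ on finitely generated free groups with $M(F_n)=U^{\otimes n}$, which takes free products to tensor products. For $U=\Q[G]$ it is $M(F)=\Q[\Hom(F,G)]$. In general one uses the same formulas, with the coproduct for repeated letters and the antipode for inverses. An automorphism $\gamma$ acts by $M(\gamma^{-1})$.

\section{The proofs of the main theorems}\label{3}

The simplices $\sigma$ with $A(\sigma)\neq1$ form a subcomplex $\mathbb S_n^+$ of $\mathbb S_n$, because deleting spheres can only enlarge $A(\sigma)$. Put
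\[ \overline C=C(\mathbb S_n)/C(\mathbb S_n^+). \]
This complex is spanned by the non-empty simplices with $A(\sigma)=1$. We regard $K_c$ as a submodule of $\overline C_{2n-c}$. The theorems follow from the next three propositions, which are proved in Subsections \ref{s1}--\ref{s3}.

\begin{prop}\label{P1}
The map $\sigma\mapsto A(\sigma)$ is $\Gamma_n$-equivariant and induces a homotopy equivalence $\mathbb S_n^+\simeq\FF_n$.
\end{prop}

\begin{prop}\label{P2}
The modules $K_c$, $1\leq c\leq n$, form a subcomplex $K$ of $\overline C$ with differential $\partial''$, and $K\to\overline C$ is a quasi-isomorphism. Each $K_c$ is a sum of induced modules as described in Theorem \ref{A}.
\end{prop}

\begin{prop}\label{P3}
The complex $\Hom_{\Gamma_n}(K,U^{\otimes n})$ is isomorphic to the depth $n$ part of the Chevalley--Eilenberg chain complex of $\s(U)$. The term given by $K_c$ corresponds to $(\Lambda^c\s(U))_n$.
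\end{prop}

\begin{proof}[Proof of Theorem \ref{A}]
Since $\mathbb S_n$ is contractible, Propositions \ref{P1} and \ref{P2} show that the homology of $K$ at $K_c$ is $\widetilde H_{2n-c-2}(\FF_n)$. The poset $\FF_n$ has dimension $n-2$. So this group is zero for $c<n$ and equals $\St_n$ for $c=n$. This gives the exact sequence.

For $c\geq n-1$, every edge of a $c$-forest meets $*$, so $K_c=P_c$. A marked $n$-forest is a marked rose, that is, a basis of $F_n$ up to permutations and inversions. Thus $K_n$ is generated by the symbols, subject to (S1) and (S2).

An $(n-1)$-forest consists of $n-2$ loops and three edges $e_1,e_2,e_3$ from $*$ to a second vertex. Put $x_1=e_1e_2^{-1}$ and $x_2=e_2e_3^{-1}$. Contracting the three edges in turn and using (S2), we get
\[ \partial''(e_1,e_2,e_3,\dots)=[x_1,x_1x_2,\dots]-[x_1,x_2,\dots]+[x_1x_2,x_2,\dots]. \]
Every ordered basis arises in this way, so these boundaries are exactly the relations (S3).
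\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
By Theorem \ref{A}, $K\otimes\Q$ is a projective resolution of $\St_n\otimes\Q$ over $\Q[\Gamma_n]$, with $K_c$ in degree $n-c$. Now apply Proposition \ref{P3}.
\end{proof}

\subsection{The proof of Proposition \ref{P1}}\label{s1}

Order the simplices of $\mathbb S^+_n$ by reverse inclusion. Then $A$ is an equivariant map of posets to $\FF_n$. By Quillen's fibre lemma \cite{Qu}, it suffices to show that the subcomplex
\[ \mathbb S_B=\{\sigma\mid A(\sigma)\supseteq B\} \]
is contractible for each $B\in\FF_n$.

Let $\sigma\in\mathbb S_B$. Its base vertex has a non-trivial group, so every vertex with trivial group has valence at least $3$. Forgetting the base vertex therefore gives a minimal free splitting of $F_n$ with the same edges, in which $B$ is elliptic.

Conversely, suppose that $B$ is elliptic in a free splitting. Since $B\neq1$ and the edge stabilizers are trivial, $B$ fixes exactly one vertex of the Bass--Serre tree. This vertex is the unique choice of base vertex for which the resulting simplex lies in $\mathbb S_B$. The choice is compatible with contracting edges. Hence $\mathbb S_B$ is isomorphic to the complex of Theorem \ref{rel}, and is contractible. \qed

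\subsection{The proof of Proposition \ref{P2}}\label{s2}
\hspace*{\fill}

\noindent{\bf Step 1. A filtration.}
Let $\sigma$ be a simplex with $A(\sigma)=1$. Let $\sigma_0\subseteq\sigma$ consist of the spheres adjacent to the base piece, and let $v(\sigma)$ be the valence of $*$. Deleting a sphere of $\sigma\setminus\sigma_0$ changes neither $\sigma_0$ nor $v$.

Now delete a sphere of $\sigma_0$. If the dual edge is a loop, or if its other end has a non-trivial group, then the face lies in $\mathbb S_n^+$ and is zero in $\overline C$. Otherwise the other end has valence $m\geq3$, and $v$ increases by $m-2\geq1$.

Thus $v$ defines a finite filtration of $\overline C$ by subcomplexes. By the description of links, the associated graded complex is
\begin{equation}\label{gr}
\bigoplus_{\sigma_0}\ \Z\sigma_0\otimes\bigotimes_{N}C(\mathbb S(N)).
\end{equation}
Here $\sigma_0$ runs over the systems whose base piece is simply connected and adjacent to all the spheres. The group $\Z\sigma_0$ is generated by the oriented simplex $\sigma_0$, and $N$ runs over the pieces of $\sigma_0$ other than the base piece.

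\medskip
\noindent{\bf Step 2. The homology of the associated graded complex.}
If some $N$ is not simply connected, then the summand of (\ref{gr}) is acyclic by Theorem \ref{sph}. Otherwise every $N$ is a copy of $M_{0,r+1}$ for some $r\geq2$. The dual graph of $\sigma_0$ is then a wedge of $c$ graphs of ranks $r_1,\dots,r_c$. A graph of rank $1$ in this wedge is a loop, and a graph of rank $r\geq2$ consists of $r+1$ edges from $*$ to another vertex. In particular $v=n+c$.

By Theorem \ref{sph} and the K\"unneth formula, the homology of this summand is concentrated in its top degree, where it is free of rank $\prod_i(r_i-1)!$. The top simplices are the $c$-forests with the given $\sigma_0$, and the differential on them is $\partial'$. Summing over $\sigma_0$, we see that the homology of the part $v=n+c$ of (\ref{gr}) is exactly $K_c$, and that (\ref{gr}) has no other homology.

The group $\Gamma_n$ acts transitively on the systems $\sigma_0$ with a given partition $(r_1,\dots,r_c)$. The stabilizer is the automorphism group of the pointed graph, which is $\prod_r\Sigma_{r+1}\wr\Sigma_{m_r}$. For $r=1$, the group $\Sigma_2$ reverses the loop. This gives the stated decomposition of $K_c$.

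\medskip
\noindent{\bf Step 3. Conclusion.}
On $P_c$ the differential of $\overline C$ is $\partial=\partial'+\partial''$. Let $z\in K_c$. Then $\partial z=\partial''z\in P_{c+1}$, and
\[ 0=\partial^2z=\partial'\partial''z+\partial''\partial''z . \]
The two terms have $v=n+c+1$ and $v=n+c+2$ respectively, so both vanish. Hence $\partial z\in K_{c+1}$, and $K$ is a subcomplex. By Step 2, the inclusion $K\to\overline C$ is a quasi-isomorphism on associated graded complexes. Since the filtration is finite, it is a quasi-isomorphism. \qed

\subsection{The proof of Proposition \ref{P3}}\label{s3}

Write $\Gamma=\Gamma_n$ and $M=U^{\otimes n}$.

\medskip
\noindent{\bf Step 1. Transposition.}
The map $\partial'$ preserves $\sigma_0$. So the exact sequence $0\to K_c\to P_c\to P'_c$ is a sum of sequences induced from finite groups. Since $M$ is a $\Q$-vector space,
\[ \Hom_\Gamma(K_c,M)=\mathrm{coker}\bigl(\Hom_\Gamma(P'_c,M)\to\Hom_\Gamma(P_c,M)\bigr). \]
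Let $P$ be $P_c$ or $P'_c$, with the inner product in which the simplices are orthonormal. There are finitely many orbits of simplices, with finite stabilizers. Hence the norm map
\[ P\otimes_\Gamma M\to\Hom_\Gamma(P,M),\qquad
G\otimes m\mapsto\Bigl(G'\mapsto\sum_{\gamma\in\Gamma}(\gamma G,G')\,\gamma m\Bigr), \]
is an isomorphism. It turns composition with $\partial'$ or $\partial''$ into the transposed map. The transposed maps are sums of expansions, with the new edge placed first.

Therefore $\Hom_\Gamma(K_c,M)$ is spanned by pairs $(G,m)$, where $G$ is an unmarked oriented $c$-forest and $m\in M(\pi_1(G,*))$. The relations are linearity in $m$, change of orientation, isomorphisms of graphs, and the sum of the three expansions of a $4$-valent vertex. The differential $\delta$ is a sum over the unordered pairs of half-edges at $*$ which belong to different trees. Each term detaches the two half-edges from $*$, joins them at a new vertex, and connects this vertex to $*$ by a new edge.

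\medskip
\noindent{\bf Step 2. The chain groups.}
First let $c=1$, so that $G$ comes from a tree with leaves $0,\dots,r$. Let $p_i$ be the path from a fixed interior point of the tree to $*$ through the leaf $i$. For each $l$, the loops $p_l^{-1}p_i$ with $i\neq l$ form a basis of $\pi_1(G,*)$. Regard $\pi_1(G,*)$ as a subgroup of the free group on $p_0,\dots,p_r$. Restriction gives an isomorphism
\[ \bigl(U^{\otimes(r+1)}\bigr)_U\cong M(\pi_1(G,*)), \]
where $U$ acts diagonally by left multiplication. Indeed, the left-hand side is identified with $U^{\otimes r}$ by the tensors whose $l$-th factor is $1$, and on these tensors restriction is the identification given by the basis $p_l^{-1}p_i$.

So $m$ is a labelling of the leaves by $Uy$, up to the diagonal action. By Lemma \ref{or}, the term $c=1$ in rank $r$ is $T_r(Uy)_U$. By Lemma \ref{trees}, it is $\s(U)_r$.

For general $c$, the group $\pi_1(G,*)$ is the free product of the groups of the $c$ trees, and $M$ takes free products to tensor products. Each tree has an odd number of edges, so exchanging two trees changes the sign. Hence
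\[ \Hom_\Gamma(K_c,M)\cong(\Lambda^c\s(U))_n . \]
Each term of $\delta$ involves only two trees. Therefore
\begin{equation}\label{CE}
\delta(t_1\wedge\dots\wedge t_c)=\sum_{i<j}(-1)^{i+j-1}\,\delta(t_i\wedge t_j)\wedge t_1\wedge\cdots\widehat{t_i}\cdots\widehat{t_j}\cdots\wedge t_c .
\end{equation}

\medskip
\noindent{\bf Step 3. The bracket.}
Let the labelled trees $t$ and $t'$ correspond to $a,b\in\s(U)$. Consider the term of $\delta(t\wedge t')$ given by leaves $l$ of $t$ and $l'$ of $t'$. Use the diagonal actions to make the labels of $l$ and $l'$ equal to $y$. Let $a_l$ and $b_{l'}$ be the resulting Lie elements rooted at $l$ and $l'$. Then $a=\sum_la_l$ and $b=\sum_{l'}b_{l'}$.

Let $e$ be the new leaf. Contracting $e$ takes the basis $p_e^{-1}p_i$ of the new tree to the union of the bases $p_l^{-1}p_i$ and $p_{l'}^{-1}p_i$ of the old ones. So $e$ has the label $y$, and the other labels are unchanged. The edges are ordered by listing $e,l,l'$ and then the pairs at the old vertices, as in the proof of Lemma \ref{or}. The term is thus $\langle y,[a_l,b_{l'}]\rangle$, and
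\[ \delta(t\wedge t')=\langle y,[a,b]\rangle=\langle[y,a],b\rangle=-\langle[y,b],a\rangle . \]

We apply $\eta$ to this element, treating its three kinds of leaves separately.
\begin{itemize}
\item The new leaf contributes $y\otimes[a,b]$.
\item The expression $\langle[y,a],b\rangle$ is the sum over $l'$ of the trees obtained from $t'$ by replacing the label $uy$ at $l'$ with $u[y,a]=D_a(uy)$. Taking another leaf of $t'$ as the root and summing over both leaves, we get $(1\otimes D_a)\eta(t')=y\otimes D_a(b)$.
\item In the same way, the leaves coming from $t$ contribute $-y\otimes D_b(a)$.
\end{itemize}
Hence $\delta(t\wedge t')$ corresponds to $\{a,b\}$. This also shows that $\s(U)$ is closed under the Ihara bracket. By (\ref{CE}), $\delta$ is the Chevalley--Eilenberg differential. All the identifications are natural in $U$. \qed

\subsection{The proof of Corollary \ref{C}}
\hspace*{\fill}

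\noindent{\bf Step 1. Part (i).}
Take $U=\Sym\,E$. By the Cauchy formula,
\[ U^{\otimes n}=\Sym(H^*\otimes E)=\bigoplus_\lambda(S_\lambda H_\Q)^*\otimes S_\lambda E . \]
For a finite-dimensional module $V$, the group $H^i(\Gamma_n,\Hom(\St_n,V^*))$ is dual to $H_i(\Gamma_n,\St_n\otimes V)$. The isomorphism of Proposition \ref{P3} is $GL(E)$-equivariant by naturality. Taking the $S_\lambda E$-isotypic parts proves (i).

\medskip
\noindent{\bf Step 2. Low degrees in $\s=\s(\Sym\,E)$.}
Grade $\n$ by the degree in $E$, and write $y_u=uy$.

In degree $0$, both $\n$ and $\s$ are spanned by $y$. This element is central in $\s$, since $\{y,b\}=[y,b]-D_b(y)=0$.

In degree $1$, the space $\n_r$ consists of the elements $(\mathrm{ad}\,y)^{r-1}y_e$ with $e\in E$. The map $\mathrm{ad}\,y$ is injective on these, and $U^+\n_{r+1}$ is zero in degree $1$. So $\s$ is zero in degree $1$.

Now let $e,f$ be a basis of $E$, and consider the part which is linear in each of $e$ and $f$. In $\n_r$ it has dimension $r$: the words containing $y_{ef}$ contribute $1$, and those containing $y_e$ and $y_f$ contribute $r-1$. The $U$-module $\n_{r+1}$ is a graded summand of $(Uy)^{\otimes(r+1)}$, so it is free. It is zero in degree $0$ and is isomorphic to $E$ in degree $1$. Thus the corresponding part of $(\n_{r+1})_U$ has dimension $(r+1)-2$. The map $\n_r\to(\n_{r+1})_U$ is onto by (\ref{eta}). Hence this part of $\s_r$ has dimension $1$ for every $r\geq1$.

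\medskip
\noindent{\bf Step 3. Part (ii).}
Put $L=\Z[1/(n+1)!]$. The orders of the finite groups in Theorem \ref{A} are invertible in $L$. So $H_*(\Gamma_n,\St_n\otimes V)$ is the homology of the complex $K\otimes_{\Gamma_n}V$, whose terms are finitely generated free $L$-modules. Their ranks depend only on the characters of $V$ on finite subgroups. These characters are the same for $H$ and $H^*$.

The module $(H^*_\Q)^{\otimes d}$ is the multilinear part of $\Sym(H^*\otimes\Q^d)$. By Proposition \ref{P3}, the rank of $K_c\otimes_{\Gamma_n}V$ is therefore the dimension of the multilinear part of $(\Lambda^c\s)_n$ for $E=\Q^d$.

By Step 2, a non-zero exterior product of homogeneous elements of $\s$ contains $y$ at most once, and its other factors have degree at least $2$. So $1\leq c\leq1+d/2$, which is the stated range for $i=n-c$. If $d\leq1$, there is no such product in depth $n\geq2$.

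For $d=2$, the multilinear part of the complex has one basis element in $\s_n$ and one in $y\wedge\s_{n-1}$. The differential is zero because $y$ is central. This computes the homology with coefficients in $\St_n\otimes H_\Q^{\otimes2}$.

\medskip
\noindent{\bf Step 4. Part (iii).}
Let $\mathrm{IA}_n$ be the kernel of $\Gamma_n\to GL(n,\Z)$. Its orbits on the ordered bases of $F_n$ correspond to the ordered bases of $\Z^n$. By Theorem \ref{A}, the coinvariants $(\St_n)_{\mathrm{IA}_n}$ are generated by symbols $[v_1,\dots,v_n]$ for the ordered bases of $\Z^n$. The relations are antisymmetry, invariance under $v_1\mapsto-v_1$, and
\[ [v_1,v_2,\dots]=[v_1,v_1+v_2,\dots]+[v_1+v_2,v_2,\dots]. \]
By Bykovskii's theorem \cite{By} (see also \cite{CP}), this is a presentation of $\St(\Z^n)$. Part (iii) now follows from the five-term exact sequence of
\[ 1\to\mathrm{IA}_n\to\Gamma_n\to GL(n,\Z)\to1 \]
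with coefficients in $\St_n\otimes V$. \qed

\end{document}
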